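\documentclass[11pt, letterpaper, reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb, mathtools}
\usepackage[T1]{fontenc}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{mtheorem}{Theorem \ref{thm:main}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Der}{\operatorname{Der}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Kos}{\operatorname{Kos}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\Wc}{\mathcal W}
\newcommand{\Rc}{\mathcal R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fr}{\mathfrak r}

\begin{document}
\title[Noetherian enveloping algebras]{Noetherian enveloping algebras and divided powers of the adjoint module}
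\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, over any field of positive characteristic, a Lie algebra with a Noetherian enveloping algebra is finite-dimensional. In characteristic zero, we obtain the same conclusion for $\Z^n$-graded Lie algebras of vector fields on varieties of any dimension.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a field. By the Poincar\'e--Birkhoff--Witt (PBW) theorem, a finite-dimensional Lie algebra $L$ over $K$ has a Noetherian enveloping algebra $U(L)$. (The antipode makes it unnecessary to distinguish left from right.) The question of whether there are other examples goes back to Amayo and Stewart \cite[Question 27]{AS}, and it also arises in the study of Noetherian Hopf algebras \cite[Question B]{Brown}. The expected answer was formulated by Sierra and Walton in characteristic zero. We state it for any field.

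\begin{conjecture}\label{conj} \cite{SW}
If $U(L)$ is Noetherian, then $\dim L<\infty$.
\end{conjecture}

In characteristic zero, Sierra and Walton proved the Conjecture for the Witt algebra $\Der K[t]$. Andruskiewitsch and Mathieu \cite{AM} proved it for all simple $\Z^n$-graded Lie algebras over an algebraically closed field, and Mathieu extended their theorem as follows.

\begin{theorem}\label{thm:AM} \cite{AM, Mathieu}
In characteristic zero, Conjecture \ref{conj} holds for the perfect $\Z^n$-graded Lie algebras.
\end{theorem}

The case of a perfect field of positive characteristic was taken up by Summerfield and Topley \cite{ST}. They proved the Conjecture for restricted Lie algebras, and for graded Lie algebras with $\dim L_0<\infty$ in which the dimensions of the components along some ray grow like a power of $\log n$. Their method is to construct a large central subalgebra of $U(L)$.

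Our main result settles the question in positive characteristic. It needs no grading and no assumption of simplicity, perfectness or growth.

\begin{theorem}\label{thm:main}
Let $L$ be a Lie algebra over a field of characteristic $p>0$. Then $U(L)$ is Noetherian if and only if $L$ is finite-dimensional.
\end{theorem}

In particular, Theorem \ref{thm:AM} is true over every field. The proof rests on a result which is valid in all characteristics. Let $\Gamma^kL$ be the $k$-th divided power of the adjoint module, that is, the module of symmetric tensors in $L^{\otimes k}$.

\begin{theorem}\label{thm:fg}
Let $L$ be a Lie algebra over any field. If $U(L)$ is Noetherian, then the $L$-module $\Gamma^kL$ is finitely generated for every $k\geq 0$.
\end{theorem}

In characteristic $p$, the module $\Gamma^pL$ has a trivial quotient of the same dimension as $L$, so Theorem \ref{thm:main} follows.

In characteristic zero we do not prove the Conjecture, which remains open there. However, Theorem \ref{thm:fg} and an Artin--Rees argument give the following result. It applies to positively graded Lie algebras, which are outside the scope of Theorem \ref{thm:AM}.

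\begin{theorem}\label{thm:vect}
Assume that $K$ has characteristic zero, and let $F$ be a finitely generated field extension of $K$. Then Conjecture \ref{conj} holds for every $\Z^n$-graded Lie algebra which embeds in $\Der_K F$.
\end{theorem}

The grading need not be related to $F$. For vector fields on a curve the conclusion is known without any grading, by work of Buzaglo \cite{Buzaglo} and of Buzaglo and Ingalls \cite{BI}; for full Lie algebras of derivations, see \cite{BB}. Our proof does not use the theorem of Sierra and Walton, and so gives a new proof of it.

Theorem \ref{thm:fg} is proved in three steps. Section \ref{sec:weil} bounds the coinvariants of $\Gamma^kL$. Section \ref{sec:koszul}, which contains the main new argument, establishes a finiteness property for certain $U(L)$-bimodules. Section \ref{sec:fg} combines the two. Theorem \ref{thm:vect} is proved in Section \ref{sec:vect}, and Theorem \ref{thm:main} in Section \ref{sec:main}.

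\section{Conventions and Preliminaries}

\subsection{\it Conventions about modules and bimodules}

The field $K$ is arbitrary unless otherwise stated. We fix a Lie algebra $L$ with a totally ordered basis $(e_i)_{i\in I}$, and write $U=U(L)$. Modules are left modules. As in \cite{AM}, the homogeneous components of a \emph{$\Z^n$-graded} Lie algebra are required to be finite-dimensional.

A $U$-bimodule is called \emph{left finite} if it is finitely generated as a left module. If $X$ is a bimodule and $M$ is a module, we make $X\otimes M$ a bimodule by
\begin{align*}
x(v\otimes m)&=xv\otimes m, & (v\otimes m)x&=vx\otimes m-v\otimes xm & (x\in L).
\end{align*}
There are isomorphisms of left modules
\begin{equation}\label{eq:tor}
\Tor^U_q(X\otimes M,K)\simeq \Tor_q^U(X,M).
\end{equation}
Indeed, if $Q_\bullet$ is a free resolution of $K$, then $M\otimes Q_\bullet$ with the diagonal action is a free resolution of $M$, and $(X\otimes M)\otimes_U Q_\bullet=X\otimes_U(M\otimes Q_\bullet)$.

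The homology $H_q(L,M)=\Tor_q^U(K,M)$ is computed by the Chevalley--Eilenberg complex $M\otimes\Lambda L$. For $\omega=y_1\wedge\dots\wedge y_q$, we take its differential to be
\begin{align*}
\partial(m\otimes\omega)=\sum_j(-1)^{j-1}y_jm\otimes\omega_j
+\sum_{i<j}(-1)^{i+j-1}m\otimes[y_i,y_j]\wedge\omega_{ij},
\end{align*}
where the subscripts of $\omega$ indicate omitted factors. Cartan's formula then reads
\begin{equation}\label{eq:cartan}
\partial(m\otimes x\wedge\omega)=xm\otimes\omega+m\otimes x.\omega-x\wedge\partial(m\otimes\omega).
\end{equation}
Here $x.\omega$ is the adjoint action, and $x\wedge{}$ operates on the exterior factor.

\subsection{\it Consequences of Noetherianity}

A \emph{section} of $L$ is a quotient of a Lie subalgebra. The next lemma is standard, cf.\ \cite[Lemma 2.1]{AM}. We include a proof to show that the characteristic plays no role.

\begin{lemma}\label{basic}
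Assume that $U$ is Noetherian.
\begin{enumerate}[leftmargin=*,label=\rm{(\alph*)}]
\item\label{b:section} Every section of $L$ is finitely generated and has a Noetherian enveloping algebra.
\item\label{b:solv} Every solvable section of $L$ is finite-dimensional.
\item\label{b:tor} If $X$ is a left finite bimodule and $M$ is a finitely generated module, then each $\Tor^U_q(X,M)$ is a finitely generated module. In particular, $\dim H_q(L,M)<\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B$ be a subalgebra of $L$. By the PBW theorem, $UB\cap L=B$ and $U$ is free over $U(B)$. The first fact gives the ascending chain condition on subalgebras, and the second shows that $U(B)$ is Noetherian. This proves (a). The enveloping algebra of an abelian section is a polynomial ring, so abelian sections are finite-dimensional, and (b) follows.

For (c), resolve $M$ by finitely generated free modules. Then $\Tor_q^U(X,M)$ is a subquotient of the left module $X^r$ for some $r$. The last assertion is the case $X=K$.
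\end{proof}

\subsection{\it Divided powers and Koszul complexes}

For $x\in L$, set $x^{(k)}=x^{\otimes k}\in\Gamma^kL$. Let $\alpha=(\alpha_i)_{i\in I}$ be a multi-index with $|\alpha|=\sum\alpha_i=k$. We denote by $e^{(\alpha)}$ the sum of the distinct tensor monomials in which each $e_i$ occurs $\alpha_i$ times. These elements form a basis of $\Gamma^kL$, and
\begin{align*}
\Big(\sum t_ie_i\Big)^{(k)}=\sum_{|\alpha|=k}t^\alpha e^{(\alpha)}.
\end{align*}
Hence the $x^{(k)}$ span $\Gamma^kL$ when $K$ is infinite. After an extension of scalars, a linear identity on $\Gamma^kL$ can therefore be checked on the elements $x^{(k)}$. We do so below without further comment.

Define commuting operators $\iota_i$ by $\iota_ie^{(\alpha)}=e^{(\alpha-\epsilon_i)}$, where $\epsilon_i$ is the $i$-th unit multi-index and the right side is $0$ if $\alpha_i=0$. The inclusion of $L$-modules $\delta\colon\Gamma^kL\to\Gamma^{k-1}L\otimes L$ is given by
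\begin{align*}
\delta(\gamma)&=\sum_i\iota_i\gamma\otimes e_i, &\text{so that}&& \delta(x^{(k)})&=x^{(k-1)}\otimes x.
\end{align*}
The \emph{Koszul complex} $\Kos_m(L)$ is the complex of $L$-modules
\begin{align*}
\Gamma^mL\longrightarrow\Gamma^{m-1}L\otimes L\longrightarrow\Gamma^{m-2}L\otimes\Lambda^2L\longrightarrow\cdots\longrightarrow\Lambda^mL
\end{align*}
with differential
\begin{equation}\label{eq:kappa}
\kappa(\gamma\otimes\omega)=\sum_i\iota_i\gamma\otimes e_i\wedge\omega.
\end{equation}
The complex $\Kos_m(E)$ is defined in the same way for any vector space $E$.

\begin{lemma}\label{koszul}
For $m>0$, the complex $\Kos_m(E)$ is acyclic.
\end{lemma}

\begin{proof}
We may assume that $\dim E<\infty$. The complex $\bigoplus_m\Kos_m(E)$ turns direct sums of vector spaces into tensor products, so we may assume that $E=Ke$. Then $\kappa$ maps $e^{(m)}\otimes 1$ to $e^{(m-1)}\otimes e$, and the assertion is clear.
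\end{proof}

\section{Coinvariants of divided powers}\label{sec:weil}

\noindent No finiteness hypothesis is made in this section. We use the complex dual to the Weil algebra, whose acyclicity is classical \cite{Cartan}. As we need it in infinite dimension and in every characteristic, we give the proof.

\subsection{\it The Weil complex}

Set
\begin{align*}
\Wc=\bigoplus_{a,q\geq0}\Gamma^aL\otimes\Lambda^qL,
\end{align*}
where $\Gamma^aL\otimes\Lambda^qL$ has degree $2a+q$. Both $\partial$ and $\kappa$ operate on $\Wc$ with degree $-1$.

\begin{lemma}\label{weil}
The operator $\partial+\kappa$ is a differential, and $H_n(\Wc)=0$ for all $n>0$.
\end{lemma}

\begin{proof}
We must check that $\partial\kappa+\kappa\partial$ vanishes on $x^{(a)}\otimes\omega$. This is clear if $a=0$, so let $a\geq1$. Since $x.x^{(a-1)}=0$, formula \eqref{eq:cartan} gives
\begin{align*}
\partial\kappa(x^{(a)}\otimes\omega)=x^{(a-1)}\otimes x.\omega-x\wedge\partial(x^{(a-1)}\otimes\omega).
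\end{align*}
On the other hand, $\delta(y.x^{(a)})=y.x^{(a-1)}\otimes x+x^{(a-1)}\otimes[y,x]$ for $y\in L$. For $\omega=y_1\wedge\dots\wedge y_q$, it follows that
\begin{align*}
\kappa\partial(x^{(a)}\otimes\omega)
&=x\wedge\partial(x^{(a-1)}\otimes\omega)+\sum_j(-1)^{j-1}x^{(a-1)}\otimes[y_j,x]\wedge\omega_j\\
&=x\wedge\partial(x^{(a-1)}\otimes\omega)-x^{(a-1)}\otimes x.\omega.
\end{align*}
This proves the first assertion.

The operator $\kappa$ preserves $a+q$, and $\partial$ lowers it. So the conditions $a+q\leq m$ define an exhaustive filtration of $\Wc$ by subcomplexes, with successive quotients $\Kos_m(L)$. The first quotient is $K$ in degree $0$, and the others are acyclic by Lemma \ref{koszul}.
\end{proof}

\subsection{\it An upper bound}

For $k=2$ and in characteristic zero, the following bound is also a consequence of an exact sequence of Pirashvili \cite{Pirashvili}.

\begin{lemma}\label{upper}
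For every $k\geq1$, we have
\begin{align*}
\dim H_0(L,\Gamma^kL)\leq\sum_{a=0}^{k-1}\dim H_{2k-2a-1}(L,\Gamma^aL).
\end{align*}
\end{lemma}

\begin{proof}
Let $\Wc'\subset\Wc$ be the subcomplex defined by $a<k$. The quotient $\Wc/\Wc'$ vanishes in degrees $<2k$, and in degrees $2k+1$ and $2k$ it is $\partial\colon\Gamma^kL\otimes L\to\Gamma^kL$. By Lemma \ref{weil},
\begin{align*}
H_0(L,\Gamma^kL)=H_{2k}(\Wc/\Wc')\simeq H_{2k-1}(\Wc').
\end{align*}
Now filter $\Wc'$ by $a$. The successive quotients are the Chevalley--Eilenberg complexes of the modules $\Gamma^aL$, $a<k$, shifted by $2a$. The bound follows.
\end{proof}

\subsection{\it A lower bound in positive characteristic}

The next lemma is the only place where positive characteristic is used.

\begin{lemma}\label{frobenius}
In characteristic $p>0$, we have $\dim H_0(L,\Gamma^pL)\geq\dim L$.
\end{lemma}

\begin{proof}
Define a linear map $\varphi\colon\Gamma^pL\to L$ by sending each $e_i^{(p)}$ to $e_i$ and every other $e^{(\alpha)}$ to $0$. It is surjective. Its $i$-th coordinate $\varphi_i$ is the restriction of $(e_i^*)^{\otimes p}$, where $e_i^*$ is the $i$-th coordinate on $L$. For $x,y\in L$, we get
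\begin{align*}
\varphi_i(y.x^{(p)})=p\,e_i^*(x)^{p-1}e_i^*([y,x])=0.
\end{align*}
Hence $\varphi$ factors through $H_0(L,\Gamma^pL)$.
\end{proof}

\section{Finiteness of Koszul cohomology}\label{sec:koszul}

\noindent A module with finite-dimensional coinvariants need not be finitely generated. To close this gap, we realize $\Gamma^kL$ as the right coinvariants of a bimodule $N_k$. The $N_k$ need not be left finite a priori, but we will show that their Koszul cohomology is.

\subsection{\it The bimodules \texorpdfstring{$N_k$}{Nk}}

Consider the bimodules $P_k=U\otimes\Gamma^kL$ and the maps
\begin{align*}
D\colon P_{k+1}&\to P_k, & D(u\otimes\gamma)&=\sum_i ue_i\otimes\iota_i\gamma.
\end{align*}
The multiplication $U\otimes L\to U$ is a map of bimodules, since $uxy-u[x,y]=uyx$. As $\delta$ is $L$-linear, $D$ is a map of bimodules as well. Set
\begin{align*}
N_k=P_k/D(P_{k+1}).
\end{align*}
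Informally, a left module map from $N_k$ to $M$ is a homogeneous polynomial map $\xi\colon L\to M$ of degree $k$ such that $x.\xi(x)=0$.

\begin{lemma}\label{coinv}
The bimodule $N_0$ is the trivial bimodule $K$. For every $k$, the left module $N_k\otimes_UK$ is isomorphic to $\Gamma^kL$.
\end{lemma}

\begin{proof}
We have $N_0=U/UL$. The map $u\otimes\gamma\mapsto u.\gamma$ identifies $P_k\otimes_UK$ with $\Gamma^kL$. The map $\Gamma^{k+1}L\to\Gamma^kL$ induced by $D$ sends $x^{(k+1)}$ to $x.x^{(k)}=0$, so it is zero.
\end{proof}

Let the $\iota_i$ act on the second factor of $P_k$. They commute with $D$, so they induce maps $N_k\to N_{k-1}$. For $m\geq0$, formula \eqref{eq:kappa} therefore defines two complexes of bimodules
\begin{align*}
\widetilde C_m&=\bigoplus_{q=0}^mP_{m-q}\otimes\Lambda^qL, &
C_m&=\bigoplus_{q=0}^mN_{m-q}\otimes\Lambda^qL,
\end{align*}
with cohomological degree $q$. There is a natural surjection $\pi\colon\widetilde C_m\to C_m$. We fix $m$ for the rest of this section.

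\subsection{\it Weights}

Let $S$ be a finite subset of $I$. Write $L=V_S\oplus E_S$, where $V_S$ is spanned by the $e_i$ with $i\in S$ and $E_S$ by the other $e_i$. Set
\begin{align*}
P_k(S)&=U\otimes\Gamma^kV_S\subset P_k, & R_k(S)&=P_k(S)\cap D(P_{k+1}).
\end{align*}
These are left submodules of $P_k$, and $\iota_iR_k(S)\subset R_{k-1}(S)$. When the multi-indices $\alpha$ and $\beta$ have disjoint supports, we write $(u\otimes e^{(\alpha)})e^{(\beta)}$ for $u\otimes e^{(\alpha+\beta)}$, and we extend this notation linearly.

For a finite subset $J$ of $I$, let $e_J\in\Lambda L$ be the ordered exterior product of the $e_j$, $j\in J$. The \emph{$S$-weight} of an element $u\otimes e^{(\alpha)}\otimes e_J$ of $\widetilde C_m$ is the integer
\begin{align*}
\sum_{i\notin S}\alpha_i+|J\setminus S|.
\end{align*}
The differential $\kappa$ preserves the $S$-weight. Hence the image under $\pi$ of the span of the elements of $S$-weight $\leq a$ is a subcomplex of left modules of $C_m$. We denote it by $C_m(S,a)$. Note that
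\begin{itemize}[leftmargin=*]
\item $C_m(S,m)=C_m$;
\item $C_m(S,0)$ is a finitely generated left module;
\item $C_m(S,a)\subset C_m(S',a)$ whenever $S\subset S'$.
\end{itemize}

Finally, let $\Rc(S,a)$ be the span of the elements of $\widetilde C_m$ of the form
\begin{equation}\label{eq:rel}
re^{(\beta)}\otimes e_J,
\end{equation}
where $r\in R_k(S)$ for some $k\leq m$, the multi-index $\beta$ is supported outside $S$, and $|\beta|+|J\setminus S|=a$.

\begin{lemma}\label{top}
Let $y\in\ker\pi$ be a sum of elements of $S$-weight $\leq a$. Then its component of $S$-weight $a$ belongs to $\Rc(S,a)$.
\end{lemma}

\begin{proof}
Write $y=\sum_Jy_J\otimes e_J$. Each $y_J$ lies in the image of $D$. Fix $J$ and set $b=a-|J\setminus S|$. Then
\begin{align*}
y_J=\sum_{|\beta|\leq b}r_\beta e^{(\beta)},
\end{align*}
where the $\beta$ are supported outside $S$ and $r_\beta\in P_{m-|J|-|\beta|}(S)$. If $|\beta|=b$, the operator $\prod_i\iota_i^{\beta_i}$ sends $y_J$ to $r_\beta$. This operator commutes with $D$, so $r_\beta$ lies in the image of $D$, as required.
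\end{proof}

\subsection{\it Lowering the weight of a cocycle}

Assume now that $U$ is Noetherian. For each finite $S$, the module $P_k(S)$ is free of finite rank, so $R_k(S)$ is finitely generated. Each generator is the image under $D$ of an element which involves only finitely many indices. We can therefore choose a finite set $S'\supset S$ such that
\begin{equation}\label{eq:Sprime}
R_k(S)\subset D\big(P_{k+1}(S')\big)\qquad\text{for all }k\leq m.
\end{equation}

\begin{lemma}\label{drop}
For $a\geq1$, we have $\pi(\Rc(S,a))\subset C_m(S',a-1)$.
\end{lemma}

\begin{proof}
Consider an element \eqref{eq:rel}. If $\beta$ or $J$ involves an index in $S'\setminus S$, then its $S'$-weight is at most $a-1$, and we are done.

Otherwise, $\beta$ is supported outside $S'$ and $|\beta|+|J\setminus S'|=a$. By \eqref{eq:Sprime} we have $r=D(f)$ for some $f=\sum_\alpha u_\alpha\otimes e^{(\alpha)}$, where each $\alpha$ is supported in $S'$. Then
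\begin{align*}
D(fe^{(\beta)})=re^{(\beta)}+\sum_{i:\,\beta_i>0}\ \sum_\alpha u_\alpha e_i\otimes e^{(\alpha+\beta-\epsilon_i)}.
\end{align*}
Tensor this equality with $e_J$. The left side is killed by $\pi$, and every term of the double sum has $S'$-weight $a-1$.
\end{proof}

\begin{lemma}\label{lower}
For $a\geq1$, every cocycle in $C_m(S,a)$ is cohomologous in $C_m$ to a cocycle in $C_m(S',a-1)$.
\end{lemma}

\begin{proof}
Write the cocycle as $\pi(z+z')$, where $z$ has $S$-weight $a$ and $z'$ is a sum of elements of smaller $S$-weight. Then $\kappa(z+z')$ lies in $\ker\pi$, and its component of $S$-weight $a$ is $\kappa z$. By Lemma \ref{top}, we have $\kappa z\in\Rc(S,a)$.

The quotient by $\Rc(S,a)$ of the part of $\widetilde C_m$ of $S$-weight $a$ is the tensor product of complexes
\begin{align*}
\Big(\bigoplus_{k+q=m-a}\big(P_k(S)/R_k(S)\big)\otimes\Lambda^qV_S\Big)\otimes\Kos_a(E_S).
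\end{align*}
Since $a\geq1$, it is acyclic by Lemma \ref{koszul}. The class of $z$ in this quotient is a cocycle, so $z=\kappa w+y$ for some $w\in\widetilde C_m$ and $y\in\Rc(S,a)$. Thus $\pi(z+z')$ is cohomologous to $\pi(y+z')$, which belongs to $C_m(S',a-1)$ by Lemma \ref{drop}.
\end{proof}

\begin{cor}\label{leftfinite}
If $U$ is Noetherian, then the bimodules $H^q(C_m)$ are left finite for all $q$ and $m$.
\end{cor}

\begin{proof}
Put $S_0=\emptyset$ and $S_{j+1}=S_j'$. These sets depend on $m$, but not on any cocycle. Every cocycle lies in $C_m=C_m(S_0,m)$. After $m$ applications of Lemma \ref{lower}, we find that it is cohomologous to a cocycle in $C_m(S_m,0)$. So the cohomology of $C_m$ is a subquotient of the finitely generated left module $C_m(S_m,0)$.
\end{proof}

\section{Finite generation of divided powers}\label{sec:fg}

\noindent We now rebuild $N_k$ from the complexes $C_m$, by the usual device of Koszul duality.

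\subsection{\it A resolution of \texorpdfstring{$N_k$}{Nk}}

Fix $k\geq1$ and set
\begin{align*}
T=\bigoplus_{j+q+a=k}N_j\otimes\Lambda^qL\otimes\Gamma^aL,
\end{align*}
with cohomological degree $q$ and with
\begin{align*}
d(v\otimes\omega\otimes\gamma)=\sum_i\big(\iota_iv\otimes e_i\wedge\omega\otimes\gamma+v\otimes e_i\wedge\omega\otimes\iota_i\gamma\big).
\end{align*}
The operators $\iota_i$ on the two outer factors all commute, so $d^2=0$. Since $\delta$ is $L$-linear, $T$ is a complex of bimodules. Let $T'$ be the subcomplex defined by $a<k$.

\begin{lemma}\label{resolution}
\begin{enumerate}[leftmargin=*,label=\rm{(\alph*)}]
\item\label{r:qis} The projection of $T$ onto its summand $N_k$, placed in degree $0$, is a quasi-isomorphism.
\item\label{r:filt} The complex $T'$ has a finite filtration by subcomplexes of bimodules whose successive quotients are $C_{k-a}\otimes\Gamma^aL$, for $0\leq a<k$.
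\item\label{r:quot} The complex $T/T'$ is the bimodule $K\otimes\Gamma^kL$, placed in degree $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first term of $d$ lowers $j$ and preserves $a$. The second lowers $a$ and preserves $j$. The kernel of the projection in (a) is the subcomplex defined by $j<k$. When it is filtered by $j$, the successive quotients are the complexes $N_j\otimes\Kos_{k-j}(L)$, which are acyclic by Lemma \ref{koszul}. This proves (a). Filtering $T$ by $a$ gives (b) and (c), since $N_0=K$.
\end{proof}

\subsection{\it Proof of Theorem \ref{thm:fg}}

For a bounded complex of bimodules $X$, let $\HH_n(X)$ be the $n$-th homology of the derived tensor product $X\otimes^{\mathbf L}_UK$. It is a left $U$-module. The functors $\HH_n$ are invariant under quasi-isomorphisms, and they take short exact sequences of complexes to long exact sequences. By the hyperhomology spectral sequence, $\HH_0(X)$ has a finite filtration whose successive quotients are subquotients of the modules $\Tor^U_q(H^q(X),K)$.

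\begin{proof}[Proof of Theorem \ref{thm:fg}]
We use induction on $k$, starting with $\Gamma^0L=K$. Let $k\geq1$ and assume that $\Gamma^aL$ is finitely generated for all $a<k$.

For $a<k$, the complex $C_{k-a}\otimes\Gamma^aL$ has cohomology $H^q(C_{k-a})\otimes\Gamma^aL$. By \eqref{eq:tor},
\begin{align*}
\Tor_q^U\big(H^q(C_{k-a})\otimes\Gamma^aL,\,K\big)\simeq\Tor_q^U\big(H^q(C_{k-a}),\,\Gamma^aL\big).
\end{align*}
This module is finitely generated by Corollary \ref{leftfinite} and Lemma \ref{basic}\ref{b:tor}. Hence $\HH_0(C_{k-a}\otimes\Gamma^aL)$ is finitely generated. By Lemma \ref{resolution}\ref{r:filt}, so is $\HH_0(T')$.

Next, $\HH_0(T/T')=H_0(L,\Gamma^kL)$ by Lemma \ref{resolution}\ref{r:quot}. This space is finite-dimensional by Lemma \ref{upper}, Lemma \ref{basic}\ref{b:tor} and the induction hypothesis.

Finally, $\HH_0(T)\simeq N_k\otimes_UK\simeq\Gamma^kL$ by Lemmas \ref{resolution}\ref{r:qis} and \ref{coinv}. The exact sequence of left modules
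\begin{align*}
\HH_0(T')\longrightarrow\HH_0(T)\longrightarrow\HH_0(T/T')
\end{align*}
now shows that $\Gamma^kL$ is finitely generated.
\end{proof}

\section{Graded Lie algebras of vector fields}\label{sec:vect}

\noindent This section proves Theorem \ref{thm:vect}. It is not needed for Theorem \ref{thm:main}.

\subsection{\it Lie algebras which are linear over an extension field}

We begin with an application of Theorem \ref{thm:fg} for $k=2$.

\begin{lemma}\label{linear}
Let $K\subset F$ be fields of characteristic zero, and let $L$ be a $K$-subalgebra of a finite-dimensional Lie algebra $\fg$ over $F$. If $U(L)$ is Noetherian, then $\dim_KL<\infty$.
\end{lemma}

\begin{proof}
We may assume that $L$ spans $\fg$ over $F$. Let $\fr$ be the radical of $\fg$. By Lemma \ref{basic}\ref{b:solv}, $L\cap\fr$ is finite-dimensional over $K$. Passing to $L/(L\cap\fr)\subset\fg/\fr$, we may assume that the Killing form $\langle\,,\rangle$ of $\fg$ is nondegenerate.

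The Killing form induces a $K$-linear map $H_0(L,\Gamma^2L)\to F$, which sends the class of $x\otimes y+y\otimes x$ to $2\langle x,y\rangle$. By Theorem \ref{thm:fg}, its image $E$ is finite-dimensional over $K$. Choose an $F$-basis $x_1,\dots,x_r$ of $\fg$ inside $L$. Then $y\mapsto(\langle y,x_i\rangle)_i$ is a $K$-linear embedding of $L$ in $E^r$.
\end{proof}

\subsection{\it Subalgebras of positively graded Lie algebras}

In this subsection the field is arbitrary, $L=\bigoplus_{n\geq1}L_n$ is positively graded, and $U=\bigoplus_{n\geq0}U_n$ is assumed to be Noetherian. The subalgebras considered need not be graded. The first lemma uses the classical Rees ring proof of the Artin--Rees lemma.

\begin{lemma}\label{AR}
For every subalgebra $B$ of $L$, there is an integer $c$ such that $B\cap L_{\geq c}\subset[B,B]$.
\end{lemma}

\begin{proof}
The polynomial ring $U[s,t]$ is Noetherian. Extend the grading of $U$ to it by giving $s$ and $t$ the degree $-1$, and let $A$ be the component of degree $0$. Every left ideal $\fb$ of $A$ satisfies $\fb=A\cap U[s,t]\fb$, so $A$ is left Noetherian. Setting $s=1$ identifies $A$ with the Rees ring $\bigoplus_{n\geq0}U_{\geq n}t^n$.

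Put $\fa=UB$. The left ideal $\bigoplus_n(\fa\cap U_{\geq n})t^n$ of the Rees ring is generated by its terms with $n<c$, for some $c$. Therefore
\begin{align*}
\fa\cap U_{\geq c}=\sum_{n<c}U_{\geq c-n}(\fa\cap U_{\geq n})\subset U_{\geq1}\fa.
\end{align*}
Since $U$ is free over $U(B)$, we have $\fa=U\otimes_{U(B)}U(B)B$, and so
\begin{align*}
\fa/U_{\geq1}\fa=K\otimes_{U(B)}U(B)B=B/[B,B].
\end{align*}
Thus $B\cap L_{\geq c}$ has zero image in $B/[B,B]$.
\end{proof}

\begin{lemma}\label{core}
Every subalgebra $B$ of finite codimension in $L$ contains an ideal of $L$ of finite codimension.
\end{lemma}

\begin{proof}
Let $B_1=\{x\in B\mid[L,x]\subset B\}$ be the kernel of the action of $B$ on $L/B$; this is the first step of the standard filtration of a transitive Lie algebra \cite{GS}. It is an ideal of $B$ of finite codimension. By the Jacobi identity,
\begin{align*}
[L,[B_1,B_1]]\subset[B,B_1]\subset B_1.
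\end{align*}
By Lemma \ref{AR}, there is an integer $c$ such that $\fm=B_1\cap L_{\geq c}$ lies in $[B_1,B_1]$. Hence $[L,\fm]\subset B_1\cap L_{\geq c}=\fm$, so $\fm$ is an ideal of $L$. Since $L$ is finitely generated, $L_{\geq c}$ has finite codimension, and so does $\fm$.
\end{proof}

\subsection{\it Proof of Theorem \ref{thm:vect}}

We apply Lemma \ref{core} to the isotropy subalgebra of the generic point.

\begin{proof}[Proof of Theorem \ref{thm:vect}]
Let $L\subset\Der_KF$ be $\Z^n$-graded, with $U(L)$ Noetherian. The lexicographic order on $\Z^n$ gives a decomposition $L=L^-\oplus L_0\oplus L^+$. By Lemma \ref{basic}\ref{b:section}, the subalgebra $L^+$ is generated by finitely many homogeneous elements. For a large integer $b$, the linear form $(m_1,\dots,m_n)\mapsto\sum_ib^{n-i}m_i$ is positive on their degrees, so it defines a positive grading of $L^+$. Likewise $L^-$ has a positive grading. As $\dim L_0<\infty$, we may assume that $L$ is positively graded.

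Consider the Lie algebra $L_F=F\otimes L$ over $F$. The field $F$ is a localization of a finitely generated commutative $K$-algebra, so the enveloping algebra $F\otimes U(L)$ of $L_F$ is Noetherian. Let $B$ be the kernel of the $F$-linear map
\begin{align*}
L_F&\to\Der_KF, & f\otimes x&\mapsto fx.
\end{align*}
It has finite codimension over $F$, and $B\cap L=0$.

We claim that $B$ is a subalgebra of $L_F$. Let $\sum f_i\otimes x_i$ and $\sum g_j\otimes y_j$ belong to $B$, so that the derivations $X=\sum f_ix_i$ and $Y=\sum g_jy_j$ are zero. In $\Der_KF$ we then have
\begin{align*}
\sum_{i,j}f_ig_j[x_i,y_j]=[X,Y]-\sum_jX(g_j)y_j+\sum_iY(f_i)x_i=0,
\end{align*}
which proves the claim.

By Lemma \ref{core}, applied over $F$, the subalgebra $B$ contains an ideal $\fm$ of $L_F$ of finite codimension. Since $\fm\cap L=0$, the Lie algebra $L$ embeds in $L_F/\fm$. It is therefore finite-dimensional by Lemma \ref{linear}.
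\end{proof}

\section{Proof of the Main Result}\label{sec:main}

\noindent It remains to compare Theorem \ref{thm:fg} with the lower bound of Section \ref{sec:weil}.

\begin{mtheorem}
Let $L$ be a Lie algebra over a field of characteristic $p>0$. Then $U(L)$ is Noetherian if and only if $L$ is finite-dimensional.
\end{mtheorem}

\begin{proof}
If $\dim L<\infty$, then $U(L)$ is Noetherian by the PBW theorem. Conversely, assume that $U(L)$ is Noetherian. By Theorem \ref{thm:fg}, the module $\Gamma^pL$ is finitely generated, so $H_0(L,\Gamma^pL)$ is finite-dimensional. By Lemma \ref{frobenius}, $L$ is finite-dimensional.
\end{proof}

The theorem also applies to integral forms of Lie algebras of characteristic zero.

\begin{cor}
Let $A$ be a commutative ring in which some prime number is not invertible, for instance $A=\Z$. Let $L$ be a Lie algebra over $A$ which is a free $A$-module of infinite rank. Then its enveloping algebra over $A$ is not Noetherian.
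\end{cor}

\begin{proof}
Choose a maximal ideal $\fm$ of $A$ which contains a prime number. The enveloping algebra of $L/\fm L$ over $A/\fm$ is a quotient of that of $L$, and it is not Noetherian by Theorem \ref{thm:main}.
\end{proof}

\begin{remark}
By Lemmas \ref{upper} and \ref{frobenius}, every Lie algebra of characteristic $2$ satisfies
\begin{align*}
\dim L\leq\dim H_3(L,K)+\dim H_1(L,L).
\end{align*}
The adjoint module of a finitely generated Lie algebra is finitely generated. So for $p=2$, Theorem \ref{thm:main} already follows from Section \ref{sec:weil} and Lemma \ref{basic}.
\end{remark}

\begin{remark}
In characteristic zero, Theorem \ref{thm:fg} shows that a counterexample to Conjecture \ref{conj} would have finitely generated symmetric powers. This property alone does not force finite dimension: all tensor powers of the adjoint module of the positive Witt algebra are Noetherian \cite{FKK}. A further argument is therefore needed for the Conjecture in characteristic zero, even for positively graded Lie algebras.
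\end{remark}

\end{document}
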